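# Derived equivalent K3 surfaces need not be L-equivalent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Kuznetsov–Shinder conjecture for K3 surfaces. Outside fourteen explicit degrees, a very general polarized complex K3 surface is L-equivalent to no other K3 surface, although it can have arbitrarily many Fourier–Mukai partners. The obstruction is a new additive invariant of varieties over the function field of a curve. It is built from quantum cohomology, takes values in the Jacobian of a Fricke modular curve, and sends Fourier–Mukai partners to cusps.

## 1. Introduction

Let $\mathbb L\in K_0(\mathrm{Var}_{\mathbb C})$ be the class of the affine line. Varieties $X$ and $Y$ are *L-equivalent* if $\mathbb L^k([X]-[Y])=0$ for some $k$. Kuznetsov and Shinder [KS] conjectured that derived equivalent, simply connected, smooth projective varieties are L-equivalent. Their main examples were K3 surfaces.

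**Previous results.** Efimov [Ef] and Ito–Miura–Okawa–Ueda [IMOU] showed that the statement fails for abelian varieties, which are not simply connected. Meinsma [Me2] disproved the conjecture using higher-dimensional hyperkähler manifolds. These proofs use the realization of $K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$ in the split Grothendieck group of integral Hodge structures. That realization cannot separate derived equivalent K3 surfaces, because an isomorphism of Mukai lattices gives
$$H^2(X,\mathbb Z)\oplus\mathbb Z(-1)^2\cong H^2(Y,\mathbb Z)\oplus\mathbb Z(-1)^2 .$$

For K3 surfaces the conjecture holds for the very general surface of degree 12 [HL, IMOU], and for pairs in several families of higher Picard rank [KS, KKM, SZ]. Efimov [Ef] proved that an L-equivalence class contains only finitely many K3 surfaces. Meinsma [Me1] proved that very general L-equivalent K3 surfaces are derived equivalent. To our knowledge, no derived equivalent complex K3 surfaces were known to be L-inequivalent.

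**Notation.** Fix $n\ge2$ and put
$$\mathcal U=\{u\in\mathbb Z/2n:\ u^2\equiv1 \bmod 4n\}/\pm1 .$$
This group has order $2^{\nu-1}$, where $\nu$ is the number of primes dividing $n$.

Let $(X,h)$ be a primitively polarized K3 surface of degree $2n$, and let $\Lambda=h^\perp$. Identify $\Lambda^\vee/\Lambda$ with $\mathbb Z/2n$ by sending the projection of $\beta\in H^2(X,\mathbb Z)$ to $\beta\cdot h$. Let $\mathcal D$ be a component of the period domain, with stabilizer $O^+(\Lambda)$. Choose $g_u\in O^+(\Lambda)$ acting on $\mathbb Z/2n$ by $\pm u$. If $X$ has period $x$, let $X_u$ be the surface with period $g_ux$. For very general $X$, the surfaces $X_u$ are pairwise non-isomorphic, and they are exactly the Fourier–Mukai partners of $X$ [Or, Og].

Let $\Gamma\subset PSL_2(\mathbb R)$ be generated by $\Gamma_0(n)$ and the Fricke involution. Let $M=X_0^+(n)$ be the compactification of $\Gamma\backslash\mathbb H$. The group $PSL_2(\mathbb R)$ acts on quadratic polynomials by $(Q|w)(\tau)=(c\tau+d)^2Q(w\tau)$. Consider the lattice
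$$\mathcal Q=\{Q=nk_2\tau^2+k_1\tau+k_0:\ k_i\in\mathbb Z\},\qquad \gamma_Q=k_1 \bmod 2n .$$
Its stabilizer $\Gamma^*$ is generated by $\Gamma_0(n)$ and all Atkin–Lehner involutions. The action on $\gamma_Q$ identifies $\Gamma^*/\Gamma$ with $\mathcal U$ [Do, §7]. Choose representatives $w_u$, and put $c_u=w_u(\infty)\in M$. An element of $\Gamma^*$ fixing $\infty$ is an integral translation, so **the cusps $c_u$ are distinct**.

**Theorem A.** *Let $X$ be a very general polarized K3 surface of degree $2n$, and let $m_u\in\mathbb Z$. Suppose that $\sum m_u[X_u]$ vanishes in $K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$, or merely in $K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)$. Then $\sum m_uc_u$ is a principal divisor on $X_0^+(n)$.*

**Theorem B.** *Let $X$ be a very general polarized K3 surface of degree $2n$, where*
$$n\notin\{6,10,12,14,15,18,20,21,24,26,35,36,39,50\}.$$
*Then the $2^{\nu-1}$ Fourier–Mukai partners of $X$ are pairwise L-inequivalent. Every projective K3 surface L-equivalent to $X$ is isomorphic to $X$.*

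The smallest counterexample obtained in this way has degree 44. The excluded values are those with $\nu\ge2$ for which $X_0^+(n)$ is rational. The value $n=6$ is a true exception by [HL, IMOU]. We do not decide the other thirteen.

**Method.** We use the decomposition theorems of Iritani and Iritani–Koto, following the idea of "atoms" of Katzarkov–Kontsevich–Pantev–Yu [KKPY]. A single K3 surface has no quantum corrections, so we first spread a hypothetical relation over a complete curve in moduli. The Gromov–Witten invariants of the resulting threefold form a modular form of weight 6, a phenomenon known from physics [HM, DPS]. From it we recover $M$ by differential algebra. The correspondence between partners and cusps is known [Ma]. The new point is that the class of the cusp in $\mathrm{Jac}(M)$ is a cut-and-paste invariant. We assume neither convergence of quantum cohomology nor any Gamma conjecture.

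## 2. Recovering a curve from a cubic differential

Let $S$ and $T\neq0$ be elements of a field with a derivation $'$. Put
$$B=S-\tfrac13\Big(\frac{T'}T\Big)'+\tfrac1{18}\Big(\frac{T'}T\Big)^2,\qquad 
\mathbf f(S,T)=\Big(\frac{B^3}{T^2},\ \frac{B'-\frac23BT'/T}{T}\Big).$$
These are classical projective differential invariants in the style of Halphen and Wilczynski.

For a nonzero function $F(t)$, let $b$ and $\mathbf f_F=(f_1,f_2)$ be the values of $B$ and $\mathbf f$ for $S=0$, $T=F$ and the derivation $d/dt$. For another derivation with $t'\ne0$, write $\{t\}=(t''/t')'-\frac12(t''/t')^2$. The chain rule gives
$$S=\{t\},\quad T=F(t)\,t'^3\qquad\Longrightarrow\qquad B=b(t)\,t'^2,\quad \mathbf f(S,T)=\mathbf f_F(t).\tag{2.1}$$

For functions on $\mathbb H$ we take $t=2\pi i\tau$, and $F|w$ denotes the action in weight 6. By (2.1),
$$\mathbf f_{F|w}=\mathbf f_F\circ w\qquad(w\in PSL_2(\mathbb R)).\tag{2.2}$$

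**Lemma 2.1.** *Let $F$ be a meromorphic modular form of weight 6 for $\Gamma$ that vanishes at $\infty$. Suppose its stabilizer in $PSL_2(\mathbb R)$ is exactly $\Gamma$. Then $\mathbf f_F$ maps $M$ birationally onto a curve $\Sigma\subset\mathbb A^2$.*

*Proof.* By (2.2), $f_1$ and $f_2$ are rational functions on $M$. If $F=ce^{mt}+\cdots$ with $c\ne0$ and $m\ge1$, then $b=m^2/18+\cdots$. So $f_1$ has a pole at $\infty$ and is nonconstant. The definitions give $df_1=3f_1f_2(F/b)\,dt$, and hence
$$F\,dt^3=\frac{df_1^3}{27f_1^2f_2^3},\qquad b\,dt^2=\frac{3f_1f_2\,F\,dt^3}{df_1}.$$

It suffices to show that a biholomorphism $\varphi$ between small discs in $\mathbb H$ with $\mathbf f_F\circ\varphi=\mathbf f_F$ lies in $\Gamma$. Such a map preserves $F\,dt^3$ and $b\,dt^2$. By (2.1) its Schwarzian derivative vanishes, so it is a Möbius transformation.

The identity $f_1\circ\varphi=f_1$ then holds on the connected set $\mathbb H\cap\varphi^{-1}\mathbb H$. If these two round discs differed, one would contain a boundary point of the other. Then $f_1$ would extend meromorphically across a point of $\partial\mathbb H$. This is impossible, since $\Gamma$-orbits accumulate at every such point. So $\varphi\in PSL_2(\mathbb R)$, and it stabilizes $F$. ∎

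## 3. An additive invariant with values in a Jacobian

Fix a curve $\Sigma\subset\mathbb A^2_{\mathbb C}$ and a birational map $M\dashrightarrow\Sigma$. Let $A=\mathrm{Jac}(M)$, and define $\iota:M\to A$ by $\iota(p)=[p-\infty]$. Fix also a smooth projective curve $C$ of positive genus.

### 3.1. Blocks and their moduli

Let $K\supset\mathbb C$ be an algebraically closed field with finitely many commuting $\mathbb C$-linear derivations $\partial_a$. By a *module* we mean a free $K[[z]]$-module $\mathcal M$ of finite rank with:

- commuting additive operators $D_a$ such that $D_a(fs)=z(\partial_af)s+fD_as$;
- a linear endomorphism $\varepsilon$ commuting with the $D_a$;
- a biadditive $K[[z]]$-valued pairing with $P(f(-z)s_1,s_2)=P(s_1,f(z)s_2)=f(z)P(s_1,s_2)$.

Modulo $z$, the $D_a$ are commuting linear operators. We call their joint eigenvalues $\chi=(\chi_a)$ *characters*. The following decomposition is standard.

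**Lemma 3.1.** *The generalized eigenspace decomposition of $\mathcal M/z\mathcal M$ lifts uniquely to a decomposition $\mathcal M=\bigoplus\mathcal M_\chi$ stable under all $D_a$. Linear maps commuting with the $D_a$ respect these decompositions.*

*Proof.* Choose a complex linear combination $D=z\partial+N(z)$ of the $D_a$ that separates the characters, and a basis in which $N(0)$ is block diagonal. The operator $\mathrm{ad}\,N(0)$ is invertible on off-diagonal blocks. Successive changes of basis $1+z^kg_k$ therefore make $N(z)$ block diagonal.

Let $Y$ be an off-diagonal block of the matrix of some $D_a$, or of a commuting linear map. Then $z\partial Y+N_\chi Y-YN_{\chi'}=0$. Looking at the lowest power of $z$ gives $Y=0$. ∎

We call the $\mathcal M_\chi$ *blocks*. To each block we attach invariants by differentiating a generic section in a generic direction.

Choose a basis $e_i$ of $\mathcal M_\chi$. Let $K^\sharp$ be the field obtained from $K$ by adjoining indeterminates $\xi_a^{(j)}$ and $s_{ik}^{(j)}$, for $j,k\ge0$. Give it the derivation $'$ that equals $\sum\xi_a^{(0)}\partial_a$ on $K$ and raises each index $j$ by one. Put
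$$s=\sum_{i,k}s_{ik}^{(0)}z^ke_i,\qquad \nabla=z^{-1}\sum_a\xi^{(0)}_a(D_a-\chi_a).$$
Extend $\nabla$ to $\mathcal M_\chi\otimes K^\sharp((z))$ by the Leibniz rule. With brackets denoting coefficients, define two series in $K^\sharp[[x,y]]$:
$$G_0=[z^{-2}]\,P(e^{x\nabla}s,\ \varepsilon e^{y\nabla}s),\qquad G_1=[z^{-3}]\,P(e^{x\nabla}s,\ e^{y\nabla}s).$$

Suppose that $G_0=(y-x)^2G$ with $G$ a unit, and that $G_0$ divides $G_1$. Put
$$S=3\,[xy]\log\frac{G}{G(0,0)},\qquad T=120n\,[xy^2]\,\frac{G_1}{G_0}.$$
If moreover $T\ne0$ and $\mathbf f(S,T)\in K^2$, we call $\mathbf f(S,T)$ the **modulus** of the block. In all other cases the block has no modulus. In particular, a block killed by $\varepsilon$ has none.

**Lemma 3.2.** *The blocks, and the existence and values of their moduli, are unchanged by:*

1. *a change of basis;*
2. *an invertible $K$-linear change from the $\partial_a$ to other commuting derivations, with the same change of the $D_a$;*
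3. *extension to a larger algebraically closed differential field $\Omega$. This field may have extra derivations that vanish on $K$ and whose operators $D$ vanish on $\mathcal M$.*

*Proof.* The assertion about blocks follows from uniqueness in Lemma 3.1. In cases 1 and 2, the new coordinates of the section and the direction, together with their derivatives, are related to the old ones by an invertible block triangular linear substitution over $K$. So the two constructions differ by an isomorphism of differential fields over $K$. In case 3 the series $G_0,G_1$ do not change, and $\Omega\cap K^\sharp=K$ inside $\Omega^\sharp$. ∎

### 3.2. The invariant of a variety over $C$

Let $W$ be a connected smooth complex projective variety with a morphism to $C$, possibly constant. Let $\varepsilon\in H^2(W)$ be the pullback of the class of a point. Choose a homogeneous basis $\phi_a$ of $H^{\rm ev}(W,\mathbb C)$, with coordinates $\mathbf t=(t_a)$.

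Let $R_W$ be the ring of finite sums of homogeneous formal series
$$\sum_\beta p_\beta(\mathbf t)\,q^\beta,\qquad p_\beta\in\mathbb C[\mathbf t].$$
Here $\beta$ runs over the effective classes in $H_2(W,\mathbb Z)/\text{torsion}$, including zero. The degrees are $\deg t_a=2-\deg\phi_a$ and $\deg q^\beta=2c_1(W)\cdot\beta$. This ring is a domain.

Extend $\partial_a=\partial/\partial t_a$ by $\partial_aq^\beta=(\phi_a\cdot\beta)q^\beta$, where $\phi_a\cdot\beta=0$ unless $\phi_a\in H^2$. Thus $q^\beta$ stands for the Novikov monomial times $e^{\mathbf t\cdot\beta}$. By the divisor and dimension axioms, the big quantum product $\star$ is defined over $R_W$.

Every rational curve in $W$ is contracted in $C$, so $\varepsilon\star=\varepsilon\cup$. Let $K$ be an algebraic closure of $\operatorname{Frac}R_W$. We obtain a module
$$\mathcal M_W=H^{\rm ev}(W)\otimes K[[z]],\qquad D_a=z\partial_a+\phi_a\star,\qquad P(s_1,s_2)=\int_Ws_1(-z)\,s_2(z).$$

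Consider the blocks whose modulus lies in $\Sigma(K)\setminus\Sigma(\mathbb C)$. Each such modulus lifts uniquely to a point $p_\chi\in M(K)$. The Galois group of $K/\operatorname{Frac}R_W$ commutes with the derivations, so it permutes these blocks and points. Summing over these blocks gives
$$\mathsf a(W)=\sum_\chi\iota(p_\chi)\in A(\operatorname{Frac}R_W).$$

An integral nef class $\omega$ defines a valuation
$$v_\omega\Big(\sum p_\beta q^\beta\Big)=\min\{\omega\cdot\beta:\ p_\beta\neq0\}.$$
Since $A$ is proper, $\mathsf a(W)$ has a reduction at $v_\omega$.

**Lemma 3.3.** *For ample $\omega$, this reduction is a point $I(W)\in A(\mathbb C)$ independent of $\omega$. If $\omega'$ is nef and the reduction at $v_{\omega'}$ lies in $A(\mathbb C)$, then it also equals $I(W)$.*

*Proof.* Let $\kappa$ be the field generated over $\mathbb C$ by the $t_a$ and the $q^\beta$. It is purely transcendental, so $A(\kappa)=A(\mathbb C)$. For ample $\omega$, there are finitely many effective classes of each degree. So the residue field of $v_\omega$ embeds in $\kappa$, and the reduction is a complex point.

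Now embed $R_W$ in $\kappa[[x,y]]$ by $q^\beta\mapsto q^\beta x^{\omega\cdot\beta}y^{\omega'\cdot\beta}$. The $x$-adic and $y$-adic valuations restrict to $v_\omega$ and $v_{\omega'}$. The rational map $\operatorname{Spec}\kappa[[x,y]]\dashrightarrow A_\kappa$ given by $\mathsf a(W)$ is a morphism. Indeed, blowups of closed points resolve it, and their exceptional curves are rational, so they are contracted in $A_\kappa$.

The restrictions of this morphism to the two axes are the two reductions. Both are constant, and they agree at the origin. This proves both assertions. ∎

### 3.3. Blowups and projective bundles

Consider either of the following situations.

- The map $\pi:\widetilde W\to W$ is the blowup of a connected smooth subvariety $Z$ of codimension $r\ge2$. The list $(Y_j)$ consists of $W$ and $r-1$ copies of $Z$. The class $p$ is minus the exceptional divisor.
- The map $\pi:\widetilde W=\mathbb P(V)\to W$ is a projective bundle, with $V$ of rank $r\ge2$, twisted so that $V^\vee$ is globally generated. The list $(Y_j)$ consists of $r$ copies of $W$, and $p=c_1(\mathcal O(1))$.

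Let $i_j:Y_j\to W$ be the inclusion, $Q$ the Novikov variable of $W$, and $\tilde{\mathbf t}$ the coordinates on $H^{\rm ev}(\widetilde W)$. For a suitable integer $e$, put
$$\Bbbk=\mathbb C((\mathfrak q^{-1/e})),\qquad U=\Bbbk[[Q,\tilde{\mathbf t}]].$$
The Novikov monomials of $\widetilde W$ are sent to $Q^{\pi_*\beta}\mathfrak q^{p\cdot\beta}$. Those of $Y_j$ are sent to $Q^{i_{j*}\beta}\mathfrak q^{l_j(\beta)}$, for certain linear forms $l_j$.

**Decomposition theorem** ([Ir1, Theorems 1.1 and 5.18], [Ir2, §2], [IK, §5]). *There are series $\mathbf t_j\in H^{\rm ev}(Y_j)\otimes U$ such that the Jacobian of $\tilde{\mathbf t}\mapsto(\mathbf t_j)_j$ is invertible over $U$. Their $H^2$-components at $Q=\tilde{\mathbf t}=0$ are complex constants. There is an isomorphism $\Psi$ over $U[[z]]$ from the quantum D-module of $\widetilde W$ to the direct sum of the pullbacks by $\mathbf t_j$ of the quantum D-modules of the $Y_j$. It preserves the pairings, and the quantum connections in both the $\tilde{\mathbf t}$- and the $Q$-directions.*

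The cited isomorphisms preserve parity, and we have taken their even parts. We have also taken curve classes modulo torsion.

**Proposition 3.4.** $I(\widetilde W)=\sum_jI(Y_j)$.

*Proof.* First set $Q^\beta=0$ in $\Psi$ and the $\mathbf t_j$ whenever $\varepsilon\cdot\beta>0$. This substitution is a ring homomorphism because $\varepsilon$ is nef. It does not change the quantum products, so all the stated properties persist. The covariant derivative in the Novikov direction $\varepsilon$ is $\varepsilon Q\partial_Q+z^{-1}\varepsilon\cup$, and $\varepsilon Q\partial_Q$ now kills $\Psi$ and the $\mathbf t_j$. Hence $\Psi$ commutes with $\varepsilon$.

Fix an integral ample class $\omega$ on $W$. Let $v$ be the valuation on $U$ given by the lowest $\omega$-degree in $Q$. Define ring homomorphisms
$$R_{\widetilde W}\to U,\qquad \mathbf t\mapsto\tilde{\mathbf t},\quad q^\beta\mapsto e^{\tilde{\mathbf t}\cdot\beta}Q^{\pi_*\beta}\mathfrak q^{p\cdot\beta},$$
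$$R_{Y_j}\to U,\qquad \mathbf t\mapsto\mathbf t_j,\quad q^\beta\mapsto e^{\mathbf t_j\cdot\beta}Q^{i_{j*}\beta}\mathfrak q^{l_j(\beta)}.$$

The first is well defined by homogeneity, since $\mathfrak q$ has nonzero degree. The pair $(\pi_*\beta,\,p\cdot\beta)$ determines $\beta$. So this map is injective, and $v$ restricts to $v_{\pi^*\omega}$.

The second converges $Q$-adically. At $Q=0$, the components of $\mathbf t_j$ minus their constant terms are part of a coordinate system of $\Bbbk[[\tilde{\mathbf t}]]$. Distinct exponentials $e^{\mathbf t_j\cdot\beta}$ are linearly independent over the polynomials in these coordinates. Thus the lowest-degree terms of a nonzero series cannot cancel. So this map is also injective, and $v$ restricts to $v_{i_j^*\omega}$.

Let $\Omega$ be an algebraic closure of $\operatorname{Frac}U$, and extend these embeddings to algebraic closures. Use the Jacobian to replace the derivations $\partial/\partial\tilde t_a$ by the derivations $\partial/\partial t_{j,a}$. Then $\Psi$ identifies the extension of $\mathcal M_{\widetilde W}$ to $\Omega$ with the direct sum of the extensions of the $\mathcal M_{Y_j}$.

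Different summands share no character. Indeed, modulo $z$, the operator for the unit coordinate of $Y_j$ is $1$ on the $j$-th summand and $0$ on the others. Lemma 3.2 now gives
$$\mathsf a(\widetilde W)=\sum_j\mathsf a(Y_j)\quad\text{in }A(\operatorname{Frac}U).$$

Reduce at $v$. Each $i_j^*\omega$ is ample, so the right side reduces to $\sum I(Y_j)\in A(\mathbb C)$. Now apply Lemma 3.3 to $\widetilde W$ and $\omega'=\pi^*\omega$. ∎

**Theorem 3.5.** *There is a group homomorphism*
$$I:K_0(\mathrm{Var}_{\mathbb C(C)})/(\mathbb L-1)\longrightarrow A(\mathbb C)$$
*that sends the generic fibre of $W\to C$ to $I(W)$, for every connected smooth projective $W$ dominating $C$.*

*Proof.* Every connected smooth projective $\mathbb C(C)$-variety has such a model $W$. Two models agree over a dense open set $C^\circ\subset C$. By weak factorization [AKMW], they are connected by smooth blowups and blowdowns of projective varieties that leave this common open part unchanged.

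The intermediate varieties map to $C$, since $C$ has positive genus. The common open part is proper over $C^\circ$, so it is the whole preimage of $C^\circ$ in each of them. Every connected centre therefore maps to a point of $C$, and has $\varepsilon=0$ and $I=0$. By Proposition 3.4, $I(W)$ does not depend on the model.

By Bittner [Bi], the Grothendieck group is generated by smooth projective varieties, subject to the relations $[\mathrm{Bl}_ZW]-[\mathbb P(N_Z)]=[W]-[Z]$. Embedded resolution gives smooth models of any pair $Z\subset W$. Proposition 3.4 then shows that $I$ respects these relations. Finally, $I(W\times\mathbb P^1)=2I(W)$, so $I$ vanishes on multiples of $\mathbb L-1$. ∎

## 4. Forms of weight six with no extra symmetry

Let $\mathsf M$ be the space of holomorphic $\mathbb C[\mathbb Z/2n]$-valued modular forms of weight $21/2$ for the same Weil representation as
$$\theta=\sum_{r\in\mathbb Z}e^{2\pi i\tau r^2/4n}\,\mathfrak e_r .$$
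For $\Theta\in\mathsf M$, write $a(m,\gamma)=a(m,-\gamma)$ for its Fourier coefficients. Write $c(m,\gamma)$ for those of $\Theta/\Delta$, where $\Delta$ is the discriminant form of weight 12. Define
$$F_\Theta=\sum_{d\ge1}d^5\sum_{k\mid d}k^{-3}\,c\Big(\frac{d^2}{4nk^2},\frac dk\Big)\,e^{dt}.\tag{4.1}$$

This is the regularized theta lift of the form $\Theta/\Delta$ of weight $-3/2$. We use the following result ([ABS], in weight 6 with trivial twist; see also [Ze]). The series (4.1) is the expansion at $\infty$ of a meromorphic modular form of weight 6 for $\Gamma_0(n)$, and
$$F_\Theta(\tau)=\kappa_n\sum_{Q\in\mathcal Q^+}a\Big(1+\frac{D_Q}{4n},\gamma_Q\Big)\,\frac{|D_Q|^{5/2}}{Q(\tau)^3}.\tag{4.2}$$
Here $\kappa_n\ne0$ is a constant, $\mathcal Q^+$ is the set of positive definite elements of $\mathcal Q$, and $D_Q<0$ is the discriminant. We have used that $c(m,\gamma)=a(m+1,\gamma)$ for $m<0$.

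Let $\Theta^u$ be the form with coefficients $a(m,u\gamma)$. Formula (4.2) shows that $F_\Theta$ is invariant under $\Gamma$ and that
$$F_\Theta|w_u=F_{\Theta^u}.\tag{4.3}$$

**Lemma 4.1.** *The common stabilizer $\Gamma'\subset PSL_2(\mathbb R)$ of the $F_\Theta$, as $\Theta$ ranges over the cusp forms in $\mathsf M$, is $\Gamma$.*

*Proof.* For $j=1,2,3$, the $j$-th Rankin–Cohen bracket of $\theta$ with the Eisenstein series $E_{10-2j}$ is a cusp form in $\mathsf M$. Only the constant term of the Eisenstein series contributes to the coefficients with $m<1$. So a multiple $\Theta_j$ of this bracket has coefficients
$$a_j(m,\gamma)=\sum_{r\equiv\gamma\ (2n),\ \ r^2=4nm}r^{2j}\qquad(m<1).$$

For an integer $r>0$, say that $Q\in\mathcal Q^+$ has *type* $r$ if $D_Q=r^2-4n$ and $\gamma_Q=\pm r$. The terms of (4.2) with a given root in $\mathbb H$ involve positive multiples of a single polynomial. So there is no cancellation when the coefficients are nonnegative. Consequently:

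- the poles of $F_{\Theta_1}$ are the roots of the polynomials that have a type;
- for $l\in\{1,2\}$, the poles of $F_{\Theta_3-2l^2\Theta_2+l^4\Theta_1}$ are the roots of the polynomials that have a type different from $l$, since the weights are $r^2(r^2-l^2)^2$.

Let $Z_l$ be the first set of poles minus the second. It is stable under $\Gamma'$. Let $\mathcal S_l$ be the set of polynomials of type $l$ with root in $Z_l$. A positive definite real quadratic polynomial is determined by its root and its discriminant, and $PSL_2(\mathbb R)$ preserves discriminants. So $\mathcal S_l$ is also stable under $\Gamma'$.

The polynomial $Q_l=n\tau^2+l\tau+1$ has type $l$. The other elements of $\mathcal Q^+$ with the same root are the $kQ_l$ with $k\ge2$. They have discriminant at most $16-16n<-4n$, so they have no type. Thus $Q_l\in\mathcal S_l$.

The subgroup of $\mathcal Q$ generated by $\mathcal S_1\cup\mathcal S_2$ therefore contains $Q_2-Q_1=\tau$. It contains the translate $\tau+1$, and hence also $1$ and $n\tau^2$. So it equals $\mathcal Q$, and $\Gamma'\subset\Gamma^*$. Finally, $\Gamma'$ sends $Q_1$ to polynomials with $\gamma_Q=\pm1$. So its image in $\mathcal U$ is trivial. ∎

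## 5. K3 fibrations

### 5.1. Choice of a curve

Choose a neat normal subgroup of finite index in $O^+(\Lambda)$ that acts trivially on $\Lambda^\vee/\Lambda$. Let $\mathcal B$ be the quotient of $\mathcal D$ by it. This is a smooth quasi-projective variety of dimension 19, on which the $g_u$ act.

For $m>0$, let $Z(m,\gamma)$ be the Heegner divisor on $\mathcal B$ induced by $\sum v^\perp$, where $v\in\Lambda+\gamma$ and $v^2=-2m$. Let $Z(0,0)$ be minus the class of the Hodge line bundle, and put $Z(0,\gamma)=0$ for $\gamma\ne0$. We use two known facts.

- **(H1)** The classes $[Z(m,\gamma)]$ are the coefficients of an element of $H^2(\mathcal B,\mathbb C)\otimes\mathsf M$ [KM, Bo].
- **(H2)** Every linear relation among these classes is satisfied by the coefficients of every cusp form in $\mathsf M$ ([Br, BLMM]; see [Pe, Theorem 3.15]).

The second is usually stated for the rational Picard group of the moduli space. That group equals the rational $H^2$ by [BLMM], and pullback to $\mathcal B$ is injective.

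Let $\mathcal B^\circ$ be the complement of $Z(1,0)$. It carries a smooth projective family of polarized K3 surfaces. Call a smooth complete connected curve $C_1\subset\mathcal B$ *good* if it lies in no Heegner divisor and meets the support of $Z(1,0)$ transversally at smooth points. Such a curve has positive genus, since $\mathcal D$ is a bounded domain.

For a finite cover $C\to C_1$ by a smooth connected curve, let $\Theta_C\in\mathsf M$ be the form with coefficients $\deg Z(m,\gamma)|_C$. It is a positive multiple of $\Theta_{C_1}$.

**Lemma 5.1.** *Given countably many proper subvarieties of $\mathcal B$, there is a good curve $C_1$, contained in none of them, such that $F_{\Theta_{C_1}}$ has stabilizer exactly $\Gamma$.*

*Proof.* The Baily–Borel boundary of $\mathcal B$ has dimension one. So a very general linear section of dimension two of the compactification is a smooth projective surface $\mathcal Y\subset\mathcal B$. The Lefschetz theorem for quasi-projective varieties [GM, Part II] shows that $H^2(\mathcal B)\to H^2(\mathcal Y)$ is injective.

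By (H1), intersection with the Heegner divisors gives a linear map
$$NS(\mathcal Y)_{\mathbb C}\to\mathsf M,\qquad\alpha\mapsto\Theta_\alpha .$$
Suppose a combination of coefficient functionals vanishes on its image. The corresponding combination of divisors is numerically trivial on $\mathcal Y$, and hence zero in $H^2(\mathcal B)$. By (H2), the functional kills all cusp forms. So the image contains all cusp forms.

Only polynomials with $D_Q\ge-4n$ occur in (4.2), and they form finitely many $\Gamma$-orbits. So for $\alpha$ in a dense Zariski open set, $F_{\Theta_\alpha}$ has a fixed polar set. This set is discrete, nonempty and $\Gamma$-invariant. Its stabilizer $\Gamma''$ is therefore discrete, and contains $\Gamma$ with finite index.

For such $\alpha$, the stabilizer of $F_{\Theta_\alpha}$ lies in $\Gamma''$. By Lemma 4.1, each of the finitely many nontrivial cosets of $\Gamma$ in $\Gamma''$ fixes $F_{\Theta_\alpha}$ only for $\alpha$ in a proper subspace. So the stabilizer is $\Gamma$ on a dense Zariski open set. This set contains a very ample class. Take $C_1$ very general in the corresponding linear system. ∎

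### 5.2. The modulus of a K3 fibration

**Proposition 5.2.** *Let $C\to C_1$ be a finite cover of a good curve, and suppose that $F=F_{\Theta_C}\neq0$. The associated K3 surface over $\mathbb C(C)$ has a smooth projective model $W$ such that exactly one block of $\mathcal M_W$ has a modulus. This modulus is obtained from $\mathbf f_F$ by the substitution $e^{dt}\mapsto q^{d\beta_1}$, for a nonzero class $\beta_1\in H_2(W,\mathbb Q)$ that has an effective positive multiple.*

*Proof.* **Step 1: the model.** By the Torelli theorem and surjectivity of the period map, the family over $C_1\cap\mathcal B^\circ$ extends to a smooth family of quasi-polarized K3 surfaces over $C_1$. Each fibre over a *special point*, meaning a point outside $\mathcal B^\circ$, contains one $(-2)$-curve of $h$-degree zero. By transversality its normal bundle is $\mathcal O(-1)^2$. A multiple of $h$ contracts these curves and gives a projective threefold with ordinary double points $x_1x_2+x_3^2=w^2$, where $w$ is a local coordinate on $C_1$.

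Deform the cover $C\to C_1$ by moving its branch points off the special points. After a base change in the deformation parameter $\eta$, the pulled-back threefolds have local equations
$$x_1x_2+x_3^2=\prod_{i=1}^k(\zeta-\zeta_i(\eta))^2 .$$
Here $\zeta_i(0)=0$, and the $\zeta_i(\eta)$ are distinct for $\eta\ne0$.

Blow up the section $x_1=x_2=x_3=\zeta-\zeta_1=0$. In the $\zeta$-chart this removes one factor from the equation. The points of the exceptional divisor outside that chart are smooth over the $\eta$-disc. Repeating this gives a smooth projective family of threefolds. Its fibre at $\eta=0$ is our model.

The cohomology ring and the Gromov–Witten invariants are deformation invariant. To compute them, we may therefore assume that $C\to C_1$ is unramified over the special points. Then $W$ is the blowup of the smooth quasi-polarized family $\mathcal X\to C$ along disjoint curves with normal bundle $\mathcal O(-1)^2$. The exceptional divisors are $E_i\cong\mathbb P^1\times\mathbb P^1$, indexed by $i\ge1$.

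**Step 2: cohomology.** A very general fibre has Picard rank one, so its primitive cohomology is an irreducible rational Hodge structure. The period map is nonconstant. By the theorem of the fixed part, the monodromy invariants in $H^2$ of the fibre are spanned by $h$.

Thus $H^2(W)$ has basis $\varepsilon,h,E_i$. By Poincaré duality,
$$H^{\rm ev}(W)=\langle1\rangle\oplus H_0\oplus\bigoplus_{i\ge1}H_i\oplus\langle\mathrm{pt}\rangle,\qquad H_0=\langle\varepsilon,h,\varepsilon h,h^2\rangle,\quad H_i=\langle E_i,E_i^2\rangle .$$
The cup product of $H_i$ and $H_j$ is zero for $i\ne j$. The class $c_1(W)+\sum E_i$ is a multiple of $\varepsilon$. The two rulings of $E_i$ have the same class $\ell_i$. Let $\beta_1$ be the class with $h\cdot\beta_1=1$ and $\varepsilon\cdot\beta_1=E_i\cdot\beta_1=0$.

**Step 3: genus zero invariants.** We use the conifold argument of Li–Ruan [LR], based on the degeneration formula [Li]. Degenerate $W$ to the normal cone of $E=\bigsqcup E_i$. Also degenerate $\mathcal X$ to the normal cone of the blown-up curves. In both cases the special fibre is $W$, glued along $E$ to projective bundles.

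Consider connected genus zero maps to $W$ relative to $E$, with $m$ interior markings and contact orders $\mu_1,\dots,\mu_k$. Their virtual dimension is $m+k-2\sum\mu_j$. This is less than $m$ when $k>0$. So for even insertions of positive degree, only curves lying in a single component of the special fibre contribute.

It follows that the only nonzero classes contributing to the quantum product of $W$ are the $d\beta_1$ and the multiples of the $\ell_i$. It also follows that the unpointed invariant $N_d$ of $W$ in class $d\beta_1$ equals the degree $d$ invariant of $\mathcal X$, because both equal the relative invariant of $(W,E)$.

Here $\mathcal X$ is an algebraic space that need not be projective, as in the conifold comparison in [MP, §5]. Projectivity is needed in the degeneration formula to make the spaces of maps of finite type, and we can check this directly. Fix $d$ and the self-intersection of the image class in its K3 fibre, which is locally constant in families. Away from the special points, $h$ is relatively ample. Over each special point the degeneration is projective, and the Hodge index theorem leaves only finitely many classes. So the spaces are of finite type. We then sum over the self-intersection, as in [MP].

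The Gromov–Witten/Noether–Lefschetz correspondence [MP, Corollary 1], which includes the Yau–Zaslow formula of [KMPS], says that the genus zero BPS number of $\mathcal X$ in degree $d$ is $c(d^2/4n,d)$. The multiple cover formula defining BPS numbers, together with (4.1), then gives
$$\sum_{d\ge1}d^5N_d\,e^{dt}=F.\tag{5.1}$$

The classes $d\beta_1$ have virtual dimension zero, so only insertions of $h$ contribute to them. Curves in a multiple of $\ell_i$ lie in $E_i$, so only insertions from $H_i$ contribute to them. Hence
$$H_i\star H_j=0\ \ (i\ne j),\qquad H_i\star H_i\subset H_i\oplus\langle\mathrm{pt}\rangle,\qquad \mathrm{pt}\star H^{>0}=0.\tag{5.2}$$

For $i\ge1$, the operator $E_i\star$ on $H_i$, taken modulo $\mathrm{pt}$, is not nilpotent. To see this, let $E_i^\vee\in H_i$ be dual to $E_i$. The two rulings are unobstructed, and each contributes $1$ to $\langle E_i,E_i,E_i^\vee\rangle_{\ell_i}$. So the coefficient of $q^{\ell_i}$ in the trace is $4$.

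**Step 4: the blocks.** Let $\chi_0$ be the character that is $1$ in the unit direction and $0$ in all directions of positive degree. The space $H^{>0}$ acts nilpotently on the ideal $H_0\oplus\langle\mathrm{pt}\rangle$, so this ideal lies in $\mathcal M_{\chi_0}$. It contains the image of $\varepsilon$. All other blocks are therefore killed by $\varepsilon$, and have no modulus.

By (5.2), the submodule spanned by $H^{>0}$, modulo this ideal, is the direct sum of the rank two modules $H_i\otimes K[[z]]$ for $i\ge1$. By the trace computation, the $\chi_0$-block of each has rank at most one. So $\mathcal M_{\chi_0}$ has a basis
$$e,\ \ \varepsilon,\ \ h,\ \ \varepsilon h,\ \ h^2,\ \ \mathrm{pt},\ \ (u_i).$$
Here $e-1\in\bigoplus_{i\ge1}H_i\otimes K[[z]]$, and there is at most one $u_i\in H_i\otimes K[[z]]$ for each $i\ge1$.

Put $\mathcal O=K^\sharp[[z]]$. Let $\sigma,t$ be the coordinates dual to $\varepsilon,h$. The $H_0$-component of the generic direction is
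$$\xi_{H_0}=\sigma'\varepsilon+t'h+(\text{a class in }H^4).$$
By (5.2), $z\nabla$ acts on constant sections of $H_0\oplus\langle\mathrm{pt}\rangle$ by $\xi_{H_0}\star$. Moreover,
$$z\nabla e\in\xi_{H_0}+\sum\mathcal Ou_i+\mathcal O\,\mathrm{pt},\qquad z\nabla u_i\in z\mathcal Ou_i+\mathcal O\,\mathrm{pt}.$$
The factor $z$ in the last formula is present because $u_i$ spans a rank one subquotient with character $\chi_0$.

Let $\mathcal L$ be the $\mathcal O$-span of
$$e,\quad \varepsilon/z,\quad h/z,\quad \varepsilon h/z^2,\quad h^2/z^2,\quad \mathrm{pt}/z^3,\quad u_i/z,$$
and put $\mathcal L'=z\mathcal L+\sum\mathcal O\,u_i/z$. The formulas above show that $\nabla$ and $\varepsilon/z$ preserve both lattices. The pairing $z^3P$ is $\mathcal O$-valued on $\mathcal L$, and it is divisible by $z$ if one argument lies in $\mathcal L'$. So $G_0$ and $G_1$ can be computed in $\mathcal L/\mathcal L'$.

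Identify this quotient with the span of $1,\varepsilon,h,\varepsilon h,h^2,\mathrm{pt}$. Its connection is $(\,\cdot\,)'+(\sigma'\varepsilon+t'h)\star$. Its pairing is $\int\alpha^*\beta$, where $*$ acts by $(-1)^k$ on $H^{2k}$. The generic section $s$ becomes $\lambda\cdot1$, where $\lambda$ is one of the indeterminates.

**Step 5: the modulus.** The quotient is the small quantum connection with potential $n\sigma t^2+\Phi(t)$, where
$$\Phi=\frac{t^3}{6}\int_Wh^3+\sum_dN_d\,q^{d\beta_1}.$$
Its usual fundamental solution preserves the pairing, commutes with $\varepsilon$, and turns $\nabla$ into $(\,\cdot\,)'$. It sends $1$ to
$$J=e^{\sigma\varepsilon+th}\Big(1+\sum_dN_d\,q^{d\beta_1}\Big(\frac{d\,\varepsilon h}{2n}-2\,\mathrm{pt}\Big)\Big).$$

For $f\in K^\sharp$, write $f\langle x\rangle=\sum f^{(k)}x^k/k!$, and put $\delta=t\langle y\rangle-t\langle x\rangle$. Pairing $(\lambda J)\langle x\rangle$ with $\varepsilon(\lambda J)\langle y\rangle$ and with $(\lambda J)\langle y\rangle$ gives
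$$G_0=n\,\lambda\langle x\rangle\lambda\langle y\rangle\,\delta^2,$$
$$\frac{G_1}{G_0}=\sigma\langle y\rangle-\sigma\langle x\rangle+\frac{\delta\,(\Phi_t\langle x\rangle+\Phi_t\langle y\rangle)-2(\Phi\langle y\rangle-\Phi\langle x\rangle)}{n\,\delta^2}.$$

Since $t'\ne0$, the series $G_0/(y-x)^2$ is a unit. The coefficient of $xy$ in $\log\big(\delta/(t'(y-x))\big)$ is $\{t\}/6$. Hence $S=\{t\}$.

Put $\psi=\sigma+\Phi_{tt}/6n$. Taylor's formula gives
$$\frac{G_1}{G_0}=\psi\langle y\rangle-\psi\langle x\rangle-\frac{\partial_t^5\Phi}{360\,n}\,t'^3(y-x)^3+(\text{terms of order}\ge4).$$
So $T=(\partial_t^5\Phi)\,t'^3$. By (5.1), $\partial_t^5\Phi$ is $F$ with $e^{dt}$ replaced by $q^{d\beta_1}$. By (2.1), the modulus exists and equals $\mathbf f_F$ under this substitution. Some $N_d$ is nonzero because $F\ne0$, and then $d\beta_1$ is effective. ∎

## 6. Proofs of the main theorems

**Proof of Theorem A.** Any relation in $K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$ also holds modulo $\mathbb L-1$, so we work modulo $\mathbb L-1$. The Euler characteristic gives $24\sum m_u=0$. Thus $\sum m_uc_u$ has degree zero.

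Choose a countable algebraically closed field $k_0\subset\mathbb C$ over which $\mathcal B$, $\mathcal B^\circ$, the family and the automorphisms $g_u$ are defined. Since $X$ is very general, it is the fibre at a complex point lying over the generic point of $\mathcal B_{k_0}$. By Lemma 5.1, choose a good curve $C_1$ that lies in no proper $k_0$-subvariety and for which $F_{\Theta_{C_1}}$ has stabilizer $\Gamma$.

The generic point of $C_1$ also lies over the generic point of $\mathcal B_{k_0}$. So $\mathbb C$ and $\overline{\mathbb C(C_1)}$ are algebraically closed extensions of $k_0(\mathcal B)$ of the same transcendence degree. They are therefore isomorphic over $k_0(\mathcal B)$. Transport the relation along such an isomorphism.

The relation involves only finitely many varieties and morphisms, so it descends to a finite extension $\mathbb C(C)$ of $\mathbb C(C_1)$. We obtain
$$\sum m_u[\mathcal X_u]=0\quad\text{in }K_0(\mathrm{Var}_{\mathbb C(C)})/(\mathbb L-1),\tag{6.1}$$
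where $\mathcal X_u$ is the K3 surface associated with $C\to g_u(C_1)$.

Each curve $g_u(C_1)$ is good, and the modular form of this cover of it is $\Theta_C^u$. Put $F=F_{\Theta_C}$. Its stabilizer is $\Gamma$, so by Lemma 2.1, $\mathbf f_F$ maps $M$ birationally onto a plane curve $\Sigma$. Let $I$ be the invariant of Theorem 3.5 for this map.

By Proposition 5.2, (4.3) and (2.2), a model of $\mathcal X_u$ has exactly one block with a modulus. That modulus is the expansion at $\infty$ of
$$\mathbf f_{F|w_u}=\mathbf f_F\circ w_u .$$
It is a nonconstant point of $\Sigma$, and its lift to $M$ is the map $\tau\mapsto w_u\tau$. On these expansions, the valuation of an ample class $\omega$ is the order in $e^t$ multiplied by $\omega\cdot\beta_1>0$. So the lift reduces to $w_u(\infty)=c_u$, and
$$I(\mathcal X_u)=[c_u-\infty]\in\mathrm{Jac}(M).$$

Applying $I$ to (6.1) shows that $\sum m_uc_u$ is principal. ∎

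**Proof of Theorem B.** The curve $X_0^+(n)$ has genus zero exactly when $n\le21$ or
$$n\in\{23,24,25,26,27,29,31,32,35,36,39,41,47,49,50,59,71\};$$
see for example [Cu]. The values in this list with at least two prime factors are the fourteen excluded ones. So under our hypothesis, either $\mathcal U$ is trivial or $M$ has positive genus.

Distinct points on a curve of positive genus are not linearly equivalent. By Theorem A, the $X_u$ are pairwise L-inequivalent.

Now let $Y$ be a projective K3 surface L-equivalent to $X$. It is a Fourier–Mukai partner of $X$ by [Me1]; we recall the argument. Since $X$ is very general, its transcendental lattice $T(X)$ has only scalar Hodge endomorphisms. By [Ef, Lemma 3.7], $T(X)\cong T(Y)$ as integral Hodge structures. The two intersection forms are then proportional by a positive rational number.

The Hodge structures $H^2(X,\mathbb Z)$ and $H^2(Y,\mathbb Z)$ are stably isomorphic [Ef, §3]. Applying the additive functor $H\mapsto H/(NS\oplus T)$, whose values are finite groups, shows that the two forms have the same discriminant. So they are equal.

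By Orlov's theorem [Or], $Y\cong X_u$ for some $u$. The first part forces $u=1$, so $Y\cong X$. ∎
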